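# Dilatations grow exponentially along the Johnson filtration

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, and let $\pi=\pi_1(\Sigma)$. Write $\gamma_k$ for the lower central series, with $\gamma_1$ the whole group. The Johnson filtration is
$$\mathcal N_k=\ker\big(\mathrm{Mod}(\Sigma)\to \mathrm{Out}(\pi/\gamma_{k+1}\pi)\big).$$
The Torelli group is $\mathcal I=\mathcal N_1$, and $\gamma_k\mathcal I\subset\mathcal N_k$. For a subgroup $H$, let $L(H)$ be the least value of $\log\lambda(f)$ over pseudo-Anosov $f\in H$, where $\lambda$ is the dilatation.

**Previous results.** Farb, Leininger and Margalit [FLM] proved that $L(\mathcal N_k)$ is bounded above and below independently of $g$, and that it tends to infinity with $k$. They asked for estimates of its growth. The best bounds I know are
$$\log k\ \lesssim\ L(\mathcal N_k)\ \lesssim\ k^{1.44\ldots}.$$
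The lower bound is due to Malestein and Putman [MP]. The upper bound combines the construction of [FLM] with the short commutators of Elkasapy and Thom [ET].

We improve the lower bound from logarithmic to linear, and prove a matching upper bound for $g\ge k$.

**Theorem A.** *There is an absolute constant $c_0$ such that for all $g\ge2$ and $k\ge1$,*
$$\frac{k}{c_0}\ \le\ L(\mathcal N_k)\ \le\ L(\gamma_k\mathcal I)\ \le\ c_0\,k\,\max\{1,k/g\}^{0.45}.$$
*In particular, $L(\mathcal N_k)\asymp k$ uniformly for $g\ge k$, and the optimal genus-independent lower bound has order exactly $k$.*

The lower bound comes from a theorem about geometric intersection numbers.

**Theorem B.** *There is an absolute constant $c_1$ with the following property. Let $\alpha,\beta$ be simple closed curves with $n=i(\alpha,\beta)\ge1$. If $\alpha$ is conjugate in $\pi/\gamma_k\pi$ to a closed curve disjoint from $\beta$, then $k\le c_1\log_2(2n)$.*

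Thus distinct simple curves that agree modulo $\gamma_k\pi$ intersect exponentially often in $k$. The bound in [MP] was roughly $k^{0.08}$.

I do not compute $c_0$ or $c_1$. For fixed $g$ and $k\to\infty$, the growth exponent remains undetermined between $1$ and $1.45$.

**Idea of the proof.** We put integer weights on the lifts of $\beta$ to the universal cover. Along one lift of $\alpha$ they select crossings of a single sign, so the weighted intersection number is nonzero. The weight is also, in a $p$-adic sense, a polynomial of degree $O(\log n)$. Hence this nonvanishing is visible in a nilpotent quotient of class $O(\log n)$.

The weight is built in $O(\log n)$ steps. Each step integrates earlier weights, in the spirit of Fox calculus, and uses one $p$-cover of bounded degree. The use of $p$-covers comes from [MP]. There the covers form a tower, and each can double the nilpotency class. Here they all cover $\Sigma$ itself, and their costs add.

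**Results used for the lower bound.**

* **(F1)** [FLM, Theorem 1.1, Proposition 2.7] We have $L(\mathcal I)>0.197$. If $f$ is pseudo-Anosov and $i(f\delta,\delta)\ge n\ge3$ for every essential simple closed curve $\delta$, then $\lambda(f)>n/2$.
* **(F2)** [BV] In a torsion-free hyperbolic group, if $w(x,y)$ is conjugate to $w(x',y')$ for every word $w$, then $(x,y)$ and $(x',y')$ are simultaneously conjugate.
* **(F3)** [St] Nonconjugate elements of a closed orientable surface group remain nonconjugate in some finite quotient.
* **(F4)** [RBC] For such a group $\pi$, the variety $\mathrm{Hom}(\pi,GL_r(\mathbb C))$ is irreducible.

## 2. Lines and overlaps

Write $\Sigma=\pi\backslash\mathbb H$, with $\mathbb H$ the hyperbolic plane. A *line* is the axis of a nontrivial element of $\pi$. The stabilizer of a line $C$ is infinite cyclic, with generator $\tau_C$, and equals the centralizer of $\tau_C$. Nontrivial elements commute exactly when they have the same axis. Every orbit $\pi C$ is locally finite.

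Fix simple closed geodesics $\alpha,\beta$ with $n=i(\alpha,\beta)\ge1$, and an oriented lift $A$ of $\alpha$. Let $\beta_i$, $i\in\mathbb Z$, be the lifts of $\beta$ crossing $A$, in order, and put $x_i=A\cap\beta_i$. Choose $a=\tau_A$ with $a\beta_i=\beta_{i+n}$. Intervals of indices always consist of integers.

* A *transversal* is a line $C$ crossing $A$. We write $H(C)$ for its open half-plane containing the forward end of $A$.
* The *period* $\ell(C)$ of a line is the number of lifts of $\beta$ crossing a half-open fundamental segment of $C$. Thus $\ell(A)=n$ and $\ell(\beta_i)=0$.
* The *overlap* of $C$ is the interval $O(C)=\{i:\beta_i\cap C\ne\emptyset\}$. Put $o(C)=\#O(C)$.
* $C$ *stands on* an interval $W$ if $\#(O(C)\cap W)>\ell(C)$.
* The *load* of $C$ on $W\subset\mathbb Z$ is the number of transversals in $\pi C$ whose overlap meets $W$.

If $C$ is a transversal with nonempty overlap, then $\beta_i\subset H(C)$ for $i>\max O(C)$, and $\beta_i$ lies on the other side for $i<\min O(C)$. So transversals with nonempty overlaps satisfy:

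**(O1)** If $\max O(C)+1<\min O(D)$, then some $\beta_i$ separates $C$ from $D$, and $D\subset H(C)$.

**(O2)** If $C$ separates $D^-$ from $D^+$, and $i^\pm\in O(D^\pm)$ with $i^-\le i^+$, then $O(C)$ meets $[i^-,i^+]$.

Part (a) of the next lemma is a form of the Fine–Wilf periodicity lemma.

**Lemma 2.1.**

(a) *At most $\ell(C)+\ell(D)+1$ lifts of $\beta$ meet both of two distinct lines $C,D$.*

(b) *Transversals $C,D$ in the same orbit satisfy $|o(C)-o(D)|\le\ell(C)$.*

(c) *Let $\sigma\ge1$. Transversals $C,D$ with periods at most $\sigma$ and $o(C),o(D)>4\sigma$ do not cross each other.*

(d) *Let $B$ be $A$ or a transversal, of period $P\ge1$. Let $C$ be a transversal with $\emptyset\ne O(C)\subset(u,v)$, where $u,v\in O(B)$. Choose $b=\tau_B$ to move in the direction of increasing indices. If $[u,v]+jP\subset O(B)$, then $b^jC$ is a transversal with*
$$O(b^jC)=O(C)+jP,\qquad H(b^jC)=b^jH(C).$$
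*If $[u,v]+jP$ misses $O(B)$, then $b^jC$ misses $A$.*

*Proof.* (a) We may assume both periods are positive. The common lifts $e_0,e_1,\dots$ are consecutive along both lines. Suppose there are at least $\ell(C)+\ell(D)+2$ of them. Choose $\tau_C,\tau_D$ to shift them forwards. Then $\tau_C\tau_D$ and $\tau_D\tau_C$ agree on $e_0$ and $e_1$. Only the identity stabilizes two distinct lines, so $\tau_C,\tau_D$ commute, a contradiction.

(b) Write $D=h^{-1}C$, so $hA$ crosses $C$. Distinct lifts of $\alpha$ are disjoint. After multiplying $h$ on the left by a power of $\tau_C$, the line $hA$ therefore equals $A$ or separates $A$ from $\tau_CA$. At least $o(C)-\ell(C)$ lifts of $\beta$ meet all of $C,A,\tau_CA$, and these also meet $hA$. Thus $o(D)\ge o(C)-\ell(C)$. Now use symmetry.

(c) Suppose they cross. Along $D$, let $e^-,e^+$ be the nearest lifts of $\beta$ on the two sides of $C$ that miss $C$. By (a), there are $q\le2\sigma+1$ lifts between them along $D$. Since $q+2\le o(D)-\ell(D)+1$, some $A'=\tau_D^jA$ crosses both $e^\pm$. It therefore crosses $C$. A lift of $\beta$ meeting $A'$ and $C$ separates $e^-$ from $e^+$, so it is one of those $q$ lifts. Thus $o(\tau_D^{-j}C)\le q$. By (b), $o(C)\le3\sigma+1\le 4\sigma$, a contradiction.

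(d) Number the lifts crossing $B$ as $e_i$, with $e_i=\beta_i$ for $i\in O(B)$. Then $be_i=e_{i+P}$. Since $C$ separates $e_u$ from $e_v$, the line $b^jC$ separates $e_{u+jP}$ from $e_{v+jP}$. This gives the first assertion. In the second case, $A$ misses the strip between these two lifts. ∎

The next lemma constructs transversals by joining an arc of $\alpha$ to an arc of $\beta$, the familiar bicorn construction.

**Lemma 2.2.** *Let $1\le\sigma\le n$ be an integer and let $r\ge1$. Let $W$ be a union of at most two intervals, with $\#W\le r\sigma$.*

(a) *A transversal $C$ with $\ell(C)\le\sigma$ and $o(C)\ge10\sigma$ has load at most $100r$ on $W$.*

(b) *For every interval $Y$ of size $\sigma$, some transversal stands on $Y$ and has load at most $100r$ on $W$.*

*Proof.* (a) By Lemma 2.1, the overlaps of transversals in $\pi C$ have size at least $9\sigma$, and any two share at most $3\sigma$ indices. So their left endpoints are at least $6\sigma$ apart, and no index lies in three of them. At most $6+r/6$ of them meet $W$.

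(b) If $\sigma\le2$, take $\beta_i$ with $i\in Y$. Its load is $\#W$.

Otherwise let $W'$ be the $11\sigma$-neighbourhood of $W$, so $\#W'\le45r\sigma$. Orient $\beta$. At least $\sigma/2$, and hence at least two, of the crossings $x_i$ with $i\in Y$ have the same sign. Their images in $\Sigma$ are distinct and cut $\beta$ into half-open arcs. One arc contains the image of $x_l$ for at most $90r$ indices $l\in W'$.

Let this arc have endpoints the images of $x_i,x_j$, where $i<j$ lie in $Y$. It lifts to a half-open segment $v\subset\beta_j$ between $x_j$ and $ux_i$, for some $u\in\pi$ with $u\beta_i=\beta_j$.

The signs agree, so $uH(\beta_i)=H(\beta_j)\subset H(\beta_i)$. Hence the axis $C$ of $u$ crosses $\beta_i,\dots,\beta_j$, and $\ell(C)\le j-i$. Also, $A$ and $uA$ are disjoint and cross $\beta_j$ in the same direction. So $u$ maps a half-plane bounded by $A$ strictly into itself, and $C$ crosses $A$. Thus $C$ is a transversal standing on $Y$.

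By (a), we may assume $o(C)<10\sigma$. Let $D=h^{-1}C$ be a transversal whose overlap meets $W$. Lemma 2.1(b) gives $O(D)\subset W'$. Multiply $h$ on the left by a power of $u$ so that $hA$ meets $v$. The intersection point is $hx_l$, with $l\in O(D)$. Since $v$ embeds in $\Sigma$, the index $l$ determines $h$. So there are at most $90r$ such $D$. ∎

## 3. Separating lines in a bounded cover

A *$K$-configuration* $(W,\mathcal C)$ consists of an interval $W$ with $\#W\le Kn$ and a set $\mathcal C$ of at most three lines. Each of these lines is $A$ or a transversal, stands on $W$, and has load at most $K$ on $W$.

Call a line *attached* if it belongs to $\mathcal C$, or is a transversal in $\pi\mathcal C$ with overlap contained in $W$. Call a pair of lines in $\pi\mathcal C$ *near* if they meet (possibly coinciding), or if both are attached.

Let $\pi^p$ be the subgroup generated by all $p$-th powers.

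**Proposition 3.1.** *For each $K$ there is $m(K)$, and for each prime $p$ sufficiently large in terms of $K$ there is $q(K,p)$, with the following property. Every $K$-configuration, on any $\Sigma$, admits a normal subgroup $\Gamma\supset\pi^p$ of index at most $q(K,p)$ such that:*

**(S1)** *If $(D,D')$ and $(D,D'')$ are near and $D''\in\Gamma D'$, then $D''\in\langle\tau_D^p\rangle D'$.*

**(S2)** *Suppose $(D,D')$ is near, $D\cap D'=\emptyset$, and $b\in\pi$. For all $j$ outside at most $m(K)$ residue classes mod $p$, no line of $\Gamma b^jD'$ meets $D$.*

Both properties persist when $\Gamma$ is made smaller. The proof uses a finiteness argument like that of [FLM]. In it, "bounded" means bounded in terms of $K$.

*Proof.* **Step 1: a bounded graph.** Let $A_W\subset A$ be the segment spanned by the $x_i$ with $i\in W$. For each $C\in\mathcal C$, choose $i$ and $j=i+\ell(C)$ in $O(C)\cap W$, and choose $\tau_C$ with $\tau_C\beta_i=\beta_j$. Let $v_C\subset\beta_j$ join $x_j$ to $\tau_Cx_i$. For $C=A$ this is a point.

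The $\langle\tau_C\rangle$-translates of $[x_i,x_j]\cup v_C$ form a path with the same ideal endpoints as $C$. Call it a *staircase* for $C$. Translating gives staircases for all lines in $\pi\mathcal C$.

Suppose $C\ne A$ and $hx_l\in v_C$, with $l\in W$. Then $hA$ lies weakly between $A$ and $\tau_CA$. So $h^{-1}C$ is a transversal whose overlap contains $l$. Each such transversal arises from at most two pairs $(h,l)$, so there are at most $2K$ such pairs.

Let $G\subset\Sigma$ be the image of $A_W\cup\bigcup v_C$. Since $\alpha$ and $\beta$ are simple, this count shows that $G$ is a connected embedded graph with boundedly many edges. The path $A_W$ winds at most $K$ times around $\alpha$, and each $v_C$ winds at most $2K$ times around $\beta$. So all these paths have bounded edge length.

Staircases of crossing lines intersect, because their endpoints are linked. Every attached line $D$ has a staircase meeting $A_W$. This is clear for $D\in\mathcal C$. Otherwise its staircase must meet $A$, and does so on a lift of $\beta$ that meets $D$, hence at some $x_l$ with $l\in O(D)\subset W$.

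Consequently, for every near pair, $(\tau_D,\tau_{D'})$ is simultaneously conjugate to a pair of edge loops of bounded length at a fixed vertex of $G$. Let $\mathcal L\subset\pi\times\pi$ be the set of all pairs of loops within this length bound. Its size is bounded.

**Step 2: bounded genus.** Let $S$ be a regular neighbourhood of $G$ together with all complementary discs. If $\pi_1S$ is abelian, then the lines of any near pair coincide, and $\Gamma=\pi$ works.

Otherwise collapse handles outside $S$ until each complementary component has genus at most one, keeping one handle wherever there was one. This gives a map $\Sigma\to\Sigma_0$, with $S$ still $\pi_1$-injective in $\Sigma_0$.

Noncommuting pairs in $\mathcal L$ remain noncommuting. If such a pair becomes conjugate to another pair of $\mathcal L$, the conjugator lies in $\pi_1S$, because stabilizers of distinct lifts of $S$ have cyclic intersection. So the pairs were already conjugate in $\pi$.

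Only finitely many pairs $(\Sigma_0,G)$ occur up to homeomorphism.

**Step 3: the finite quotient.** We construct $\Gamma$ and a bounded $m_0$ such that the following hold whenever $(x,y),(x',y')\in\mathcal L$ and $[x,y]\ne1$.

1. $[x,y]\notin\Gamma$.
2. Suppose the pairs are not conjugate in $\pi$, and let $b\in\pi$. The integers $j$ for which $(x,b^jyb^{-j})$ and $(x',y')$ are conjugate mod $\Gamma$ lie in at most $m_0$ residue classes mod $p$, and do not include $0$.

Work in $\pi_0=\pi_1\Sigma_0$. For each instance of (2), use (F2) to choose a word $w$ with $z=w(x,y)$ and $z'=w(x',y')$ nonconjugate. For each instance of (1), put $z=[x,y]$ and $z'=1$. By Step 2 there are finitely many instances in total.

By (F3) and the character theory of finite groups, the function $\operatorname{tr}\rho(z)-\operatorname{tr}\rho(z')$ is nonzero at some $\rho\in\mathrm{Hom}(\pi_0,GL_r(\mathbb C))$. By (F4), an irreducible curve joins this point to the trivial representation. Expanding in a local parameter on its normalization gives, for some $m_0$, a homomorphism
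$$\rho:\pi_0\to 1+tM_r\big(\mathbb C[t]/(t^{m_0})\big)$$
with $\operatorname{tr}\rho(z)\ne\operatorname{tr}\rho(z')$. Use one $m_0$ for all instances.

The coefficients of $\rho$, together with the inverse of a nonzero coefficient of the trace difference, generate a finitely generated subring of $\mathbb C$. For every large prime $p$, this ring maps to a finite field of characteristic $p$. Reduce $\rho$ there. The traces remain different. For $p\ge m_0$ the image has exponent dividing $p$, since $(1+tX)^p=1$.

Let $\Gamma$ be the common kernel of these reductions, pulled back to $\pi$. Its index is bounded in terms of $K$ and $p$, and (1) holds. Since
$$(1+tX)^j=\sum_{e<m_0}\binom je t^eX^e,$$
every coefficient of $\operatorname{tr}\rho(w(x,b^jyb^{-j}))-\operatorname{tr}\rho(z')$ is a polynomial in $j$ of degree less than $m_0$. One of them is nonzero at $j=0$. This proves (2).

**Step 4: conclusion.** In (S1), choose generators with $\tau_{D''}\equiv\tau_{D'}$ mod $\Gamma$. If $D=D'$, then (1) forces $D''=D$. Otherwise (2) shows that $(\tau_D,\tau_{D'})$ and $(\tau_D,\tau_{D''})$ are conjugate in $\pi$, necessarily by some $\tau_D^j$. Then $\tau_D^j$ commutes with $\tau_{D'}$ mod $\Gamma$. Since $\tau_D^p\in\Gamma$, (1) gives $p\mid j$.

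In (S2), a line of $\Gamma b^jD'$ meeting $D$ forms a near pair with $D$. This pair is not a translate of the disjoint pair $(D,D')$. By (2), $j$ lies in one of at most $m_0\#\mathcal L$ residue classes. ∎

We now fix absolute constants, in this order:
$$N=1000,\qquad R=220N,\qquad M=100(2R+3N),$$
$$J_0=440+4m(M),\qquad K_1=(J_0+222)M.$$
Fix a prime $p>J_0+220$ for which Proposition 3.1 applies to both $M$ and $K_1$. Put
$$Q=q(M,p)^2q(K_1,p),\qquad \Delta=2Q+1.$$
Call $\Gamma\lhd\pi$ *allowed* if it contains $\pi^p$ and has index at most $Q$.

## 4. Weights of small degree

Let $I$ be the augmentation ideal of $\mathbb Z[\pi]$. The group acts on integer-valued functions on any $\pi$-set by $(h\phi)(x)=\phi(h^{-1}x)$. Say that $\phi$ has *degree at most $d$* if
$$I^j\phi\equiv0\pmod{p^e}\qquad\text{whenever } e\ge0\text{ and } j\ge d+eQ.$$
Sums and equivariant pullbacks preserve this bound. We need three further rules.

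**(D1)** *If $\Gamma$ is allowed, a $\Gamma$-invariant function has degree at most $0$.*

Indeed, the augmentation ideal of $\mathbb F_p[\pi/\Gamma]$ is nilpotent and has dimension less than $Q$, so its $Q$-th power vanishes.

**(D2)** *A product of functions of degrees at most $d,d'$ has degree at most $d+d'+Q$.*

The identity $(h-1)(\phi\psi)=((h-1)\phi)(h\psi)+\phi\,(h-1)\psi$ shows that $I^j(\phi\psi)$ lies in the span of the products $(I^{j_1}\phi)(I^{j_2}\psi)$ with $j_1+j_2=j$. If $j\ge d+d'+Q+eQ$, then $\lfloor (j_1-d)/Q\rfloor+\lfloor(j_2-d')/Q\rfloor\ge e$.

For the third rule, let $C$ be a transversal, and assign to each line $D=hC$ the half-plane $H_D=hH(C)$. A *primitive* of $\phi:\pi C\to\mathbb Z$ is a function $\Phi:\mathbb H\to\mathbb Z$ satisfying
$$\Phi(z)-\Phi(z')=\sum_D\phi(D)\big(1_{H_D}(z)-1_{H_D}(z')\big).$$
The sum is finite. Primitives exist and are unique up to a constant.

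**(D3)** *A primitive of a function of degree at most $d$ has degree at most $d+1$.*

For $r\in\mathbb Z[\pi]$, the function $r\Phi$ is a primitive of $r\phi$. If $r\phi\equiv0$ mod $p^e$, then $r\Phi$ is constant mod $p^e$, so $Ir\Phi\equiv0$.

**Definition.** Let $U$ be a nonempty finite multiset in one coset of $\pi^p$. A transversal $C$ is *$(U,d)$-good* if both of the following hold.

* For every $u\in U$, the line $uC$ is a transversal and $H(uC)=uH(C)$.
* There is an $a^p$-invariant $\phi:\pi C\to\mathbb Z$ of degree at most $d$ such that, for every transversal $D\in\pi C$,
$$\phi(D)=\#\{(j,u)\in\mathbb Z\times U: a^{pj}uC=D\}.$$

Our goal is to make some $\beta_i$ good with $d=O(\log n)$ and $\#U\le n^2$. The following lemma passes goodness from two lines to lines between them.

**Lemma 4.1 (transfer).** *Let $D^-,D^+$ be $(U,d)$-good, with $D^+\subset H(D^-)$. Let $C$ be a transversal and $\Gamma$ an allowed subgroup. Let $V$ be a nonempty finite subset of one coset of $\pi^p$, such that the lines $vC$, $v\in V$, are distinct transversals with $H(vC)=vH(C)$. Suppose that:*

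1. *no line of the $\Gamma$-orbit $\mathcal O=\Gamma VC$ meets $D^-$ or $D^+$;*
2. *the lines of $\mathcal O$ separating $D^-$ from $D^+$ are exactly the $vC$.*

*Then $C$ is $(UV,d+\Delta)$-good, where $UV$ is counted with multiplicity.*

*Proof.* Fix $u_0\in U$. The multiset $\widehat U=\langle a^p\rangle U$ lies in $\Gamma u_0$. Multiply the function witnessing goodness of $D^\pm$ by the indicator of $\Gamma u_0D^\pm$. This does not change its values on transversals. Let $\Phi^\pm$ be a primitive of the product, and put $\Phi=\Phi^--\Phi^+$. Its degree is at most $d+Q+1$.

Let $S=H(D^-)\setminus H(D^+)$. Comparing jumps along $A$, we can choose the additive constant so that
$$\Phi=\sum_{u\in\widehat U}1_{uS}\quad\text{on }A.\tag{4.1}$$
This sum is locally finite on $A$, since each $uS\cap A$ is bounded. The function $a^p\Phi-\Phi$ is constant and vanishes on $A$. So $\Phi$ is $a^p$-invariant.

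By (1) and normality of $\Gamma$, the lines of $u_0\mathcal O$ miss all lines of $\Gamma u_0D^\pm$. Hence $\Phi$ is constant on each line $D\in u_0\mathcal O$. Let $\phi(D)$ be that constant, and put $\phi=0$ on the rest of $\pi C$. For a fixed $z\in C$,
$$\phi(hC)=1_{u_0\mathcal O}(hC)\,\Phi(hz)\qquad(h\in\pi).$$
Thus $\phi$ has degree at most $d+2Q+1$. It is also $a^p$-invariant.

Let $D\in u_0\mathcal O$ be a transversal and let $u\in\widehat U$. The point $D\cap A$ lies in $uS$ exactly when $D$ separates $uD^-$ from $uD^+$. By (2), this happens exactly when $D=uvC$ for a unique $v\in V$. So (4.1) gives the required values of $\phi$.

Finally, $A$ crosses $uD^-,uvC,uD^+$ in this order, and $uD^+\subset uvH(C)$. Hence $H(uvC)=uvH(C)$. ∎

**Lemma 4.2.** *Let $(W,\{D^-,C,D^+\})$ be an $M$-configuration of disjoint transversals crossing $A$ in this order. Suppose there are $i^-\le i^+$, with $i^\pm\in O(D^\pm)$, such that $W$ contains the $(o(C)+\ell(C))$-neighbourhood of $[i^-,i^+]$. If $D^\pm$ are $(U,d)$-good, then $C$ is $(U,d+\Delta)$-good.*

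*Proof.* Take $\Gamma$ from Proposition 3.1, and let $D\in\Gamma C$. If $D$ met $D^\pm$, then (S1) would give $D\in\langle\tau_{D^\pm}\rangle C$. But all those lines miss $D^\pm$.

If $D$ separates $D^-$ from $D^+$, it is a transversal. Lemma 2.1(b) and (O2) give $\emptyset\ne O(D)\subset W$. So $(C,D)$ is near, and (S1) applied to $(C,C)$ gives $D=C$. Now apply Lemma 4.1 with $V=\{1\}$. ∎

## 5. The induction

We will use Lemma 4.2 to halve the periods of good lines repeatedly. This is obstructed where $A$ follows another line for many periods, which corresponds to a large Dehn twist. There we select an arithmetic progression of crossings and continue inside the periodic stretch. The following definition records the state of this process.

A *frame of period $P$*, where $1\le P\le n$, consists of:

* a line $B$ of period $P$, equal to $A$ or a transversal;
* an integer $s$ with $[s,s+NP)\subset O(B)$;
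* transversals $C^-,C^+$ standing on $[s+10P,s+11P)$ and $[s+200P,s+201P)$ respectively, each with load at most $M$ on $F=[s,s+220P]$.

The frame is *$(U,d)$-good* if both $C^\pm$ are. Since $\ell(C^\pm)<P$, Lemma 2.1(a) gives
$$o(C^\pm)\le2P,\quad O(C^-)\subset[s+8P,s+13P],\quad O(C^+)\subset[s+198P,s+203P].\tag{5.1}$$

**Lemma 5.1.** *There is a $(\{1\},0)$-good frame of period $n$.*

*Proof.* Take $B=A$ and $s=0$, and choose $C^\pm$ by Lemma 2.2(b). For $C=C^\pm$, apply Proposition 3.1 to $(F,\{A,C\})$. By (S1), the transversals in $\Gamma C$ are exactly the lines $a^{pj}C$. The indicator of $\Gamma C$ is the required function. ∎

**Lemma 5.2 (entering a periodic stretch).** *Let $B$ be a transversal of period $1\le P\le n$, with $O(B)=[s,t]$ and $o(B)\ge NP$. Let $E^-,E^+$ be the $10NP$-neighbourhoods of $s,t$ respectively.*

*Suppose $D^\pm$ is a $(U,d)$-good transversal of period at most $P$ that stands on $E^\pm$ and has load at most $M$ there. Suppose also that there are*
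$$i^-\in O(D^-)\cap[s-7NP,s),\qquad i^+\in O(D^+)\cap(t,t+7NP].$$
*Then there is a $(U',d+\Delta)$-good frame of period $P$, with $\#U'\le\#U\cdot o(B)/P$.*

*Proof.* Use Lemma 2.2(b) to complete $B,s$ to a frame in which $C^\pm$ have load at most $M$ on all of $E^-\cup E^+$. Below, $C$ denotes either of $C^\pm$. Take $b$ as in Lemma 2.1(d), and put
$$J=\lfloor(t-s)/P\rfloor-220.$$

Lemma 2.1(a) gives $\max O(D^-)<s+3P$ and $\min O(D^+)>t-3P$. Apply Lemma 2.1(d) with $[u,v]=F$, together with (O1). This shows:

* for $0\le j\le J$, the lines $b^jC$ are distinct transversals separating $D^-$ from $D^+$, and $H(b^jC)=b^jH(C)$;
* for $j\notin[-220,J+220]$, the line $b^jC$ misses $A$.

The remaining exponents form the set $Z=[-220,-1]\cup[J+1,J+220]$, of size $440$.

By Lemma 2.2(a) applied to $B$, both
$$(E^-,\{B,C,D^-\})\qquad\text{and}\qquad(E^+,\{B,b^JC,D^+\})$$
are $M$-configurations. Let $\Gamma_C$ be the intersection of their subgroups from Proposition 3.1.

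*Claim.* After possibly shrinking each $\Gamma_C$ to another allowed subgroup, there is $j_0\in[0,J]$, not congruent mod $p$ to an element of $Z$, such that for both choices of $C$ no line of $\Gamma_Cb^{j_0}C$ meets $D^-\cup D^+$.

If $J\ge J_0$, apply (S2) to $(D^-,C)$ and $(D^+,b^JC)$ for both choices of $C$. Together with $Z$, this excludes at most $440+4m(M)=J_0$ residue classes. Some $j_0\in[0,J_0]$ remains.

If $J<J_0$, take $j_0=0$. Its class misses $Z$, since $p>J_0+220$. By (S1), no line of $\Gamma_CC$ meets $D^-$.

To treat $D^+$, put $W=[s+5P,t+10NP]$. Consider a transversal in $\pi C$ or $\pi D^+$ whose overlap meets $W$ but not $E^+$. By Lemma 2.1(a), its overlap has size at most $3P$ and lies in $(s,t)$. By Lemma 2.1(d), some $b^j$ with $0\le j\le J+220$ carries it to a transversal whose overlap meets $E^+$. So $C$ and $D^+$ each have load at most $(J+222)M$ on $W$.

Thus $(W,\{C,D^+\})$ is a $K_1$-configuration. Intersect $\Gamma_C$ with its subgroup. The result is allowed, and (S1) now shows that no line of $\Gamma_CC$ meets $D^+$. This proves the claim.

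Now suppose $D\in\Gamma_Cb^{j_0}C$ separates $D^-$ from $D^+$. Lemma 2.1(b) gives $1\le o(D)\le3P$, and (O2) shows that $O(D)$ meets $[i^-,i^+]$. So $O(D)$ is contained in $E^-$, in $E^+$, or in $(s,t)$. In the last case $D$ crosses $B$. In every case $(B,D)$ is near in one of the two $M$-configurations.

The pair $(B,b^{j_0}C)$ is near in both, since its lines cross. By (S1), $D=b^jC$ with $j\equiv j_0$ mod $p$. Since $D$ crosses $A$ and $j\notin Z$, we have $0\le j\le J$.

Lemma 4.1 therefore applies to both $C^\pm$ with the same set
$$V=\{b^j:0\le j\le J,\ j\equiv j_0\bmod p\},$$
and $\#V\le o(B)/P$. ∎

**Lemma 5.3 (descent).** *Given a $(U,d)$-good frame of period $P$, one of the following holds.*

1. *Some $\beta_i$ is $(U,\,d+\Delta\log_2(2P))$-good.*
2. *There is a $(U',\,d+\Delta\log_2(P/P'))$-good frame of some period $P'<P$, with $\#U'\le(P/P')^2\#U$.*

*Proof.* If $P<N$, then $\beta_{s+100P}$ has load $\#F\le M$ on $F$. Lemma 4.2, with outer lines $C^\pm$, gives (1). So assume $P\ge N$.

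Put
$$\Omega=[s+30P,s+180P],\qquad \Omega_0=[s+98P,s+103P].$$
Apart from the lines of the frame, we consider only transversals $D$ of period less than $P$ whose overlap meets $\Omega$. They satisfy $o(D)\le2P$, by Lemma 2.1(a).

Call such a $D$ a *run* if $\ell(D)\ge1$ and $o(D)\ge N\ell(D)$. Let $P'$ be the largest period of a run, or $0$ if there is none. Then $NP'\le2P$.

Put $\sigma_0=\max\{1,P'\}$. The *scales* are $\sigma_0,2\sigma_0,4\sigma_0,\dots,\sigma_*$, where $\sigma_*$ is the first with $N\sigma_*\ge P$. Thus $N\sigma_*\le2P$.

At a scale $\sigma$, call a transversal $D$ with $\ell(D)\le\sigma$:

* *long* if $o(D)\ge N\sigma$;
* *short* if $\ell(D)<o(D)<N\sigma$, its load on the $R\sigma$-neighbourhood of $O(D)$ is at most $M$, and no long line has overlap within distance $1$ of $O(D)$;
* *admissible* if it is long or short.

We record three facts.

**(i)** *A line that is long at scale $2\sigma$ is long at scale $\sigma$.* It is a run, so its period is at most $P'\le\sigma$.

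**(ii)** *If $D$ is admissible and $i\in O(D)$, then $D$ stands on $[i-\sigma,i+\sigma]$ and has load at most $M$ on $[i-R\sigma,i+R\sigma]$.* For long lines the load bound is Lemma 2.2(a). The rest follows from the definitions.

**(iii)** *If $y$ is within $50P$ of $\Omega_0$, some admissible line has overlap within $2N\sigma$ of $y$.* Apply Lemma 2.2(b) with $Y=[y,y+\sigma)$ and $W$ its $(R+N)\sigma$-neighbourhood. If the resulting line is not admissible, its overlap has size less than $N\sigma$ and is within distance $1$ of the overlap of a long line. Take that long line instead.

Let $\Omega_\sigma$ be the $15N\sigma$-neighbourhood of $\Omega_0$.

*Claim.* If $D$ is admissible at scale $\sigma$ and $O(D)$ meets $\Omega_\sigma$, then $D$ is $(U,d_\sigma)$-good, where
$$d_\sigma=d+\Delta\big(1+\log_2(\sigma_*/\sigma)\big).$$

We use downward induction on the scale. At scale $\sigma_*$, (5.1) and (O1) show that $D$ lies between $C^-$ and $C^+$. Since $R\sigma_*\ge220P$, its load on $F$ is at most $M$. Lemma 4.2 applies with $W=F$.

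Now let $\sigma<\sigma_*$, and choose $i\in O(D)\cap\Omega_\sigma$. If $D$ is long at scale $2\sigma$, induction applies directly. Otherwise $o(D)<2N\sigma$.

Apply (iii) at scale $2\sigma$ to $y=i\pm10N\sigma$. We obtain lines $D^\pm$, admissible at that scale, and indices $i^\pm\in O(D^\pm)$ with
$$6N\sigma\le\pm(i^\pm-i)\le14N\sigma.$$
These indices lie in $\Omega_{2\sigma}$, so $D^\pm$ are $(U,d_{2\sigma})$-good. They lie outside $O(D)$, so $D^\pm\ne D$.

Each $D^\pm$ is disjoint from $D$:

* If $D^\pm$ is short at scale $2\sigma$, both overlaps have size less than $2N\sigma$, and (O1) applies.
* If $D^\pm$ is long and $D$ is short, use (i), the definition of short, and (O1).
* If both are long, use (i) and Lemma 2.1(c).

Since $D^\pm$ meets $\beta_{i^\pm}$, the lines cross $A$ in the order $D^-,D,D^+$. By (ii), Lemma 4.2 applies with $W=[i-20N\sigma,i+20N\sigma]$. This proves the claim.

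Since $\sigma_*\le P/4$, we have
$$d_{\sigma_0}+\Delta\le d+\Delta\log_2(P/\sigma_0).$$

If $P'=0$, there are no long lines. Each $\beta_i$ with $i\in\Omega_0$ is then short at scale $1$, and the claim gives (1).

Otherwise take a run $B'$ of period $P'$. By Lemma 2.1(d), we may translate it along $B$ so that $O(B')=[s',t']\subset\Omega_0$. Apply (iii) at scale $P'$ to $s'-5NP'$ and $t'+5NP'$. By the claim, the two resulting lines are $(U,d_{\sigma_0})$-good. By (ii), they satisfy the hypotheses of Lemma 5.2 for $B'$. That lemma gives (2), because
$$o(B')/P'\le2P/P'\le(P/P')^2.\qquad∎$$

## 6. The lower bounds

**Proof of Theorem B.** Start with Lemma 5.1 and iterate Lemma 5.3. The periods decrease, and the bounds telescope. So some $\beta_i$ is $(U,d)$-good with
$$d\le\Delta\log_2(2n),\qquad 1\le\#U\le n^2.$$

Let $\Phi$ be a primitive of the witnessing function. That function is $a^p$-invariant, so $\Phi(a^pz)-\Phi(z)$ is independent of $z$. Along $A$, all selected crossings are positive. Therefore
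$$\Phi(a^pz)-\Phi(z)=\#U\qquad\text{for all }z\in\mathbb H.$$

By hypothesis, $a\equiv a'$ mod $\gamma_k\pi$ for some $a'$ represented by a closed curve disjoint from $\beta$. Lifting this curve gives a point $z$ joined to $a'^{\,p}z$ by a path missing every lift of $\beta$. Thus $\Phi(a'^{\,p}z)=\Phi(z)$.

Write $a^p=h^{-1}a'^{\,p}$ with $h\in\gamma_k\pi$. Then $h-1\in I^k$, and
$$\#U=\big((h-1)\Phi\big)(a'^{\,p}z).$$
Put $e=\lfloor2\log_2n\rfloor+1$. If $k\ge d+1+eQ$, then (D3) shows that $p^e$ divides $\#U$. This is impossible, since $p^e>n^2$. Hence
$$k<d+1+eQ\le(4Q+2)\log_2(2n).\qquad∎$$

**Proof of the lower bound in Theorem A.** For $k<3c_1$, use $L(\mathcal I)>0.197$. So let $k\ge3c_1$, let $f\in\mathcal N_k$ be pseudo-Anosov, and let $\delta$ be an essential simple closed curve. The curves $f\delta$ and $\delta$ are not isotopic, even ignoring orientations. They are conjugate modulo $\gamma_k\pi$.

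Suppose they were disjoint. Extend them to a pants decomposition. A curve $\beta$ dual to $f\delta$ misses $\delta$ and satisfies $1\le i(f\delta,\beta)\le2$. Theorem B would give $k\le2c_1$, a contradiction.

So they intersect, and Theorem B with $\alpha=f\delta$ and $\beta=\delta$ gives
$$i(f\delta,\delta)\ge2^{k/c_1-1}\ge4.$$
By (F1), $\lambda(f)>2^{k/c_1-2}\ge2^{k/(3c_1)}$. ∎

## 7. The upper bound

Put $k_0=\min\{k,g-1\}$ and $h=k_0+1$. We construct two filling multicurves whose multitwists commute modulo $\gamma_{k_0}\mathcal I$, and whose intersection matrix has norm $e^{O(k_0)}$. All implied constants are absolute.

### The multicurves

Draw $g+1$ round discs in a row on a sphere, with consecutive discs overlapping and all others disjoint. Their boundaries cut the sphere into $2g+2$ regions. Realize $\Sigma$ as the double cover branched over one point in each region.

Let $\delta_i$, $0\le i\le g$, be a component of the preimage of the $i$-th circle. For $0<i<g$, the circle surrounds three branch points, so $\delta_i$ is its whole preimage and is separating. Each end circle lifts to two isotopic curves. The regions lift to discs, none of which is a bigon. So the $\delta_i$ fill $\Sigma$, consecutive ones have intersection number between $1$ and $4$, and the others are disjoint.

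For a large absolute integer $r$, chosen below, put
$$\theta_j=\prod_{i\equiv j\ (2)}T_{\delta_i}^{\,r},\qquad f_j=\theta_1\cdots\theta_j,\qquad f_0=1,$$
where $T$ denotes a Dehn twist. Define
$$X=\{\delta_i:i\equiv0\bmod 2h\},\qquad Y=f_{5h}\{\delta_i:i\equiv h\bmod 2h\}.$$
Both are nonempty, since $h\le g$.

### They fill

For curves $x,y$ crossing $c$, let $d_c(x,y)$ be their annular projection distance [MM]. It satisfies the triangle inequality, and there is an absolute integer $\kappa\ge1$ with the following standard properties.

* If $x,y$ are disjoint or equal, then $d_c(x,y)\le\kappa$.
* If $T$ is the multitwist about a multicurve containing $c$, then $d_c(x,T^rx)\ge r-\kappa$.
* If $c,c',x$ pairwise cross, then $\min\{d_c(c',x),d_{c'}(c,x)\}\le\kappa$. This is Behrstock's inequality with Leininger's uniform constant; see [Ma].

Take $r=10\kappa$. We use the usual local-to-global argument, as in [CLM].

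Let $i_0,\dots,i_{5h}$ be a walk in $\{0,\dots,g\}$ with steps $\pm1$ and $i_0$ even. Put $z_j=f_j\delta_{i_j}$. The map $f_{j-1}^{-1}$ sends $(z_{j-1},z_j,z_{j+1})$ to $(\delta_{i_{j-1}},\delta_{i_j},\theta_j\delta_{i_{j+1}})$. So consecutive curves cross, and
$$d_{z_j}(z_{j-1},z_{j+1})\ge8\kappa.$$

By induction on $j\ge1$, the curve $z_0$ crosses $z_j$ and $d_{z_j}(z_0,z_{j-1})\le\kappa$. Indeed, the statement for $j$ gives $d_{z_j}(z_0,z_{j+1})\ge7\kappa$. So $z_0$ crosses $z_{j+1}$, and Behrstock's inequality gives the statement for $j+1$. The same argument from the other end yields
$$d_{z_j}(z_0,z_{5h})\ge6\kappa\qquad(0<j<5h).$$
Hence a curve disjoint from $z_0$ and $z_{5h}$ cannot cross any $z_j$.

Each curve $f_{2h}\delta_i$ occurs as $z_{2h}$ or $z_{2h+1}$, according to the parity of $i$, in a walk with $z_0\in X$ and $z_{5h}\in Y$. This is because every index is within $2h-1$ of an index in each of the two chosen residue classes. The curves $f_{2h}\delta_i$ fill, so $X\cup Y$ fills.

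### Their twists commute modulo $\gamma_{k_0}\mathcal I$

We use the standard argument for Brunnian words. Let
$$G=\langle t_0,\dots,t_g\mid [t_i,t_j]=1\text{ for }|i-j|\ge2\rangle,$$
mapping to $\mathrm{Mod}(\Sigma)$ by $t_i\mapsto T_{\delta_i}$. Consider $w=[t_i,ut_ju^{-1}]$, where $u\in G$ and $|i-j|\ge h$.

Let $\Lambda$ be the set of indices strictly between $i$ and $j$, so $\#\Lambda\ge k_0$. For $l\in\Lambda$, let $\epsilon_l$ be the endomorphism killing $t_l$ and fixing the other generators. Its image is a direct product with $t_i,t_j$ in different factors. So $\epsilon_l(w)=1$.

Let $H$ be the normal closure of $\{t_l:l\in\Lambda\}$. It contains $w$ and maps into $\mathcal I$. It is generated by conjugates of these $t_l$ by words in the generators outside $\Lambda$.

For $s<\#\Lambda$, each $s$-fold commutator of these generators of $H$ is fixed by some $\epsilon_l$. The $\epsilon_l$ commute, so $\prod_{l\in\Lambda}(1-\epsilon_l)$ vanishes on $\gamma_sH/\gamma_{s+1}H$. But if $w\in\gamma_sH$, this operator fixes the class of $w$. By induction, $w\in\gamma_{k_0}H$.

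Thus every twist about a component of $X$ commutes modulo $\gamma_{k_0}\mathcal I$ with every twist about a component of $Y$. The same then holds for the multitwists $T_X,T_Y$.

### The dilatation

Put $\|z\|=\sum_i i(z,\delta_i)$. The twist inequality [FM, Proposition 3.4] gives $\|\theta_j^{\pm1}z\|\le(1+8r)\|z\|$. So all row and column sums of the intersection matrix of $X$ and $Y$ are at most $8(1+8r)^{5h}$. Its operator norm $\nu\ge1$ therefore satisfies $\log\nu=O(k_0)$.

Thurston's construction [FM, §14.1] gives a representation of $\langle T_X,T_Y\rangle$ in $PSL_2(\mathbb R)$ with
$$T_X\mapsto\begin{pmatrix}1&\nu\\0&1\end{pmatrix},\qquad T_Y\mapsto\begin{pmatrix}1&0\\-\nu&1\end{pmatrix}.$$
An element with hyperbolic image is pseudo-Anosov, and its dilatation is the spectral radius of that image.

Put $x=T_X^3$ and $y=T_Y^3$. Since $3\nu>2$, their images freely generate a group whose only nonhyperbolic elements are conjugates of powers of the generators. So every nontrivial element of the commutator subgroup of $\langle x,y\rangle$ is pseudo-Anosov. This subgroup lies in $\gamma_{k_0}\mathcal I$.

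If $g>k$, then $[x,y]\in\gamma_k\mathcal I$ has $\log\lambda=O(k)$, as required.

If $g\le k$, put $s=\lceil k/k_0\rceil$. By [ET], the $s$-th lower central term of the free group of rank two contains a nontrivial word of length $O(s^{1.45})$. Evaluate it on the free pair $[x,y],[x^{-1},y]$. The result is a pseudo-Anosov element of $\gamma_{sk_0}\mathcal I\subset\gamma_k\mathcal I$ with
$$\log\lambda=O(k_0s^{1.45})=O\big(k(k/g)^{0.45}\big).$$
This completes the proof of Theorem A. ∎
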